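\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\G{{\mathbb G}}
\def\N{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sq}{sq}

\title{Square-tiled surfaces and periods of toric configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

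\begin{document}

\begin{abstract}
The Masur--Veech volume of a stratum of Abelian or quadratic differentials is a
finite sum of contributions of separatrix diagrams. Zorich's computations in low
genus raised the question of whether these contributions are always combinations
of multiple zeta values. We prove that they are, for every diagram in every
Abelian stratum, and that in every quadratic stratum they are combinations of
alternating multiple zeta values. The coefficients are rational and the weight is
at most the dimension of the stratum. The proof treats a contribution as a
Feynman integral on the complement of a toric arrangement and pulls it back to a
wonderful compactification, following the method of Ceyhan and Marcolli. In the
Abelian case a second argument, based on logarithmic forms and pole subtraction,
computes the combination and bounds its depth by the genus. A discrete form of
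that argument shows that the exact generating series of the square-tiled surfaces
with a given Abelian diagram is a multiple $q$-zeta value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Zor} Zorich computed the first Masur--Veech volumes by counting
square-tiled surfaces one separatrix diagram at a time. The contributions of the
diagrams came out as multiple zeta values. Their sum over a whole Abelian stratum
is a rational multiple of $\pi^{2g}$ by Eskin and Okounkov \cite{EO}, but that
proof does not see the individual terms. It has remained open whether multiple
zeta values always suffice to express the contribution of a diagram. For the
computations behind this question, and for its weaker form about the sum over all
diagrams with $k$ cylinders, see \cite{Zor}, \cite{DGZZ0}, \cite{DGZZ1}. A diagram
with one cylinder contributes a rational multiple of $\zeta(d)$, where $d$ is the
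dimension of the stratum \cite{DGZZ1}. Certain sums of diagrams are rational
multiples of a power of $\pi$, in the minimal Abelian strata \cite{Yak} and in the
principal quadratic strata \cite{DGZZ2}. Here we treat each diagram separately,
with any number of cylinders and in any stratum.

The method comes from the work of Ceyhan and Marcolli \cite{CM} on Feynman
integrals in configuration spaces. They pull an amplitude back to a wonderful
compactification with mixed Tate strata, pass to a form with logarithmic poles,
and subtract its polar part. They point out that Brown's theorem \cite{Br2} does
not yet give multiple zeta values in their setting, because the resulting form is
not known to be defined over $\Q$. For separatrix diagrams the form is rational
from the start, and the issue is the reduction of the compactification modulo
primes.

In \S \ref{ConfSec} we construct wonderful compactifications over $\Z$ and over
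$\Z[1/2]$ for two classes of toric arrangements. Over the complex numbers these
models are due to De Concini and Gaiffi \cite{DCG}, who use the blow-up procedure
of Li \cite{Li}. We include a proof since we need to work over a ring of integers.

In \S \ref{FeynSec} we attach a graph, an amplitude and a chain of integration to
a separatrix diagram. The integral is the contribution of the diagram, up to a
rational factor. We show that the arrangement is of the first class for Abelian
differentials and of the second class for quadratic differentials.

In \S \ref{QuadSec} we deduce that every contribution is a rational combination of
alternating multiple zeta values of weight at most $d$, and of ordinary ones in
the Abelian case (Theorem \ref{MainThm}). The passage from the compactification to
a motive follows Goncharov and Manin \cite{GM}, who treated the moduli spaces
$\overline{\cM}_{0,n}$; see also \cite{Br1}. The closest earlier general result is
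Terasoma's theorem on sums over rational cones \cite{Ter}. Applied to our
integrals it gives values of multiple polylogarithms at roots of unity of
unspecified order. The idea that the minors of the matrix of such a sum should
control its ramification is due to Dupont, and is recorded in \cite{Zer} together
with a refinement by Panzer.

In \S \ref{AbSec} we return to the Abelian case and give a second proof, which
uses no motives. We slice the chain of integration and reduce to integrals in one
variable, where poles of higher order are traded for logarithmic ones and the
constants of integration are found by pole subtraction. This gives an algorithm,
whose output has weight at most $d$ and depth at most the genus
(Theorem \ref{DepthThm}).

In \S \ref{qSec} we pass from volumes to exact counts. We prove that the
generating series of the square-tiled surfaces with a given Abelian diagram is a
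multiple $q$-zeta value, again of depth at most the genus (Theorem \ref{qThm}).
This is the counterpart, for a single diagram, of the quasimodularity of the total
count \cite{EO}.

\section{Toric configuration spaces}\label{ConfSec}

Throughout this section intersections are taken in the sense of schemes. We call a
smooth variety over $\Q$ {\em mixed Tate} if its motive lies in the triangulated
category generated by the Tate motives.

\subsection{Arrangements of level one and two}

Let $\Lambda$ be a lattice and let $\cA$ be a finite family of nonzero elements of
the dual lattice $\Lambda^*$ that spans $\Lambda^*\otimes\Q$. For
$\nu\in\{1,2\}$ we say that $\cA$ has {\em level} $\nu$ if, for every subfamily
$I\subset\cA$, the torsion subgroup of $\Lambda^*/\langle I\rangle$ is killed by
$\nu$.

Fix such a family and set $S=\Spec\Z[1/\nu]$. Let $\T$ be the split torus over $S$
with character group $\Lambda^*$, and write $z^a$ for the character given by $a$.
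The {\em toric configuration space} of $\cA$ is
$$ U_\cA=\T\setminus\bigcup_{a\in\cA}H_a, \qquad H_a=\{z^a=1\}. $$
The intersection $H_I=\bigcap_{a\in I}H_a$ is the diagonalizable group with
character group $\Lambda^*/\langle I\rangle$. By the assumption on the level it is
the product of a split torus and a constant group $\{\pm1\}^j$. Thus $H_I$ is
smooth over $S$, and its connected components are translates of a split subtorus
by points of $\T(S)$.

\subsection{Wonderful compactification}

\subsubsection{Admissible triples}

Let $X$ be a connected smooth projective $S$-scheme, $\Delta=(\Delta_j)$ a finite
collection of divisors in $X$, and $\cL$ a finite set of nonempty connected closed
subschemes of positive codimension. For a set of indices $J$ put
$\Delta_J=\bigcap_{j\in J}\Delta_j$, with $\Delta_\emptyset=X$. We call
$(X,\Delta,\cL)$ {\em admissible} if the following hold.
\begin{itemize}
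\item[(a)] For $Y\in\cL\cup\{X\}$ and every $J$, the scheme $Y\cap\Delta_J$ is
empty, or smooth over $S$ and of codimension $|J|$ in $Y$.
\item[(b)] The generic fibres of all the $Y\cap\Delta_J$ are mixed Tate.
\item[(c)] The intersection of two members of $\cL$ is a disjoint union, possibly
empty, of members of $\cL$.
\end{itemize}
The {\em interior} of the triple is the complement in $X$ of all the $\Delta_j$ and
all the members of $\cL$.

\subsubsection{First step: a toric variety}

\begin{lem}\label{ToricLem}
There is an admissible triple with interior $U_\cA$.
\end{lem}

\begin{proof}
The hyperplanes $a=0$, for $a\in\cA$, cut $\Lambda\otimes\R$ into a complete fan.
Choose a smooth projective fan that refines it. Let $X$ be the corresponding toric
scheme over $S$ and $\Delta$ the collection of its boundary divisors. No $a\in\cA$
takes both signs on a cone of the fan, so $z^a$ extends to a morphism $X\to\P^1$.
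Let $\overline H_a$ be its fibre over $1$ and put
$\overline H_I=\bigcap_{a\in I}\overline H_a$. Let $\cL$ be the set of connected
components of the $\overline H_I$ for $I\neq\emptyset$. The interior is $U_\cA$.
Condition (c) holds because the intersection of a component of $\overline H_I$
with a component of $\overline H_{I'}$ is open and closed in
$\overline H_{I\cup I'}$.

Let $\kappa$ be a cone of the fan, of dimension $p$. Its chart is $\A^p\times\T'$,
where $\T'$ has character group $\kappa^\perp\cap\Lambda^*$, and its orbit is
$\{0\}\times\T'$. If $a$ is not identically zero on $\kappa$, then $z^a$ is $0$ or
$\infty$ on the orbit, and $\overline H_a$ misses the orbit. Otherwise $z^a$ is a
character of $\T'$. Near the orbit, $\overline H_I$ is therefore empty or equal to
$\A^p\times H_I'$, where the character group of $H_I'$ is a subgroup of
$\Lambda^*/\langle I\rangle$. The group $H_I'$ is smooth over $S$, and the orbits
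cover $X$. This proves (a).

It also shows that $H_I$ is dense in $\overline H_I$. After a translation, which
preserves each $\Delta_j$, a member $Y$ of $\cL$ is thus the closure of a split
subtorus. Since $Y$ is smooth, its generic fibre is a toric variety for this
subtorus. The generic fibre of $Y\cap\Delta_J$ is a union of finitely many orbits,
each a split torus, and the same is true for $Y=X$. The Gysin triangle
(\cite{Vo}, \S 3.5) now gives (b).
\end{proof}

\subsubsection{Second step: blow-ups}

\begin{lem}\label{BlowLem}
If $(X,\Delta,\cL)$ is admissible and $\cL\neq\emptyset$, then there is an
admissible triple $(\tilde X,\tilde\Delta,\tilde\cL)$ with the same interior and
with $|\tilde\cL|=|\cL|-1$.
\end{lem}

\begin{proof}
Let $Z\in\cL$ be minimal for inclusion. By (c), any other member contains $Z$ or is
disjoint from it. Let $\tilde X$ be the blow-up of $X$ along $Z$, with exceptional
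divisor $E$. (If $Z$ is a divisor, then $\tilde X=X$ and $E=Z$.) Let $\tilde\Delta$
consist of $E$ and the preimages $\tilde\Delta_j$ of the $\Delta_j$. Let
$\tilde\cL$ consist of the strict transforms $\tilde Y$ of the members $Y\neq Z$.
The interior does not change.

Let $Y\in\cL\cup\{X\}$ strictly contain $Z$. By (a), near a point of $Z$ there are
\'etale coordinates $x_1,x_2,\ldots$ over $S$ such that $Y$ is
$x_1=\cdots=x_b=0$, $Z$ is $x_1=\cdots=x_c=0$ with $c>b$, and the $\Delta_j$ through
the point are distinct hyperplanes $x_i=0$ with $i>c$. In the standard charts of
the blow-up one reads off that $\tilde Y\cap\tilde\Delta_J$ is the blow-up of
$Y\cap\Delta_J$ along $Z\cap\Delta_J$. Its intersection with $E$ is its exceptional
divisor, a projective bundle over $Z\cap\Delta_J$. This gives (a), and (b) follows
from the projective bundle and blow-up formulas (\cite{Vo}, \S 3.5). Members
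disjoint from $Z$ are not affected.

It remains to check (c) for two members $Y,Y'$ containing $Z$. The same charts show
that the ideal of $\tilde Y$ is the pullback of the ideal of $Y$ divided by the
ideal of $E$. Hence the ideal of $\tilde Y\cap\tilde Y'$ is the pullback of the
ideal of $Y\cap Y'$ divided by the ideal of $E$. So $\tilde Y\cap\tilde Y'$ is the
disjoint union of the strict transforms of the components of $Y\cap Y'$ other than
$Z$.
\end{proof}

Starting from Lemma \ref{ToricLem} and repeating Lemma \ref{BlowLem} until $\cL$ is
empty, we obtain the following.

\begin{thm}\label{WondThm}
If $\cA$ has level $\nu$, then $U_\cA$ is the complement of a relative simple normal
crossings divisor $\Delta$ in a smooth projective scheme $X_\cA$ over $\Z[1/\nu]$.
The generic fibres of $X_\cA$ and of all intersections of components of $\Delta$
are mixed Tate.
\end{thm}

\section{Feynman integrals of separatrix diagrams}\label{FeynSec}

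We recall how square-tiled surfaces are sorted by separatrix diagrams, following
\cite{KZ}, \cite{Zor}, \cite{DGZZ1}, and we write the contribution of a diagram as
an integral on a toric configuration space.

\subsection{Separatrix diagrams and their graphs}

A square-tiled surface is a closed connected oriented surface glued from unit
squares by translations and half-turns. We are given a nonempty set of corners that
contains all the cone points; thus marked points are allowed. The horizontal
segments joining these points are the horizontal saddle connections. They form a
ribbon graph, possibly disconnected, whose complement is a union of flat
cylinders. The {\em separatrix diagram} $\cD$ is this ribbon graph together with the
pairing of its boundary circles by the cylinders. We only consider diagrams that
arise in this way. We write $g$ for the genus, $k$ for the number of cylinders, $s$
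for the number of components of the ribbon graph, and $E_\cD$ for the set of saddle
connections.

Let $\Gamma$ be the connected graph whose vertices are the $2k$ boundary circles.
It has one edge for each saddle connection, joining the circles on its two sides,
and one edge for each cylinder, joining its two ends. Loops are allowed. There are
two cases.
\begin{itemize}
\item In the {\em Abelian case} only translations are used. The circles are
divided into tops and bottoms of cylinders, and this division is part of $\cD$.
Each edge of $\Gamma$ joins a top to a bottom, so $\Gamma$ is bipartite.
\item In the {\em quadratic case} the quadratic differential $dz^2$ is not a global
square, and $\Gamma$ is not bipartite.
\end{itemize}

\subsection{Feynman rules}

\subsubsection{Edge variables and conservation law}

We assign a length $\ell_e$ to each saddle connection and a width $w_i$ to each
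cylinder. At a boundary circle $c$ of the $i$-th cylinder we impose
\begin{equation}\label{conserv}
\sum_{e\in E_\cD} n_{c,e}\,\ell_e-w_i=0,
\end{equation}
where $n_{c,e}\in\{0,1,2\}$ is the number of sides of $e$ that lie on $c$. Let
$\Lambda$ be the lattice of integer solutions of \eqref{conserv}. Let
$\cA\subset\Lambda^*$ be the family of all the coordinates $\ell_e$ and $w_i$, which
is indexed by the edges of $\Gamma$. Let $C\subset\Lambda\otimes\R$ be the nonempty
open cone where all of them are positive.

The system \eqref{conserv} has rank $2k-1$ if $\Gamma$ is bipartite and rank $2k$
otherwise. Hence
$$ d:=\dim C+k $$
equals $|E_\cD|+1$ in the Abelian case and $|E_\cD|$ in the quadratic case. In both
cases this is the complex dimension of the stratum.

\begin{lem}\label{LevelLem}
The family $\cA$ has level $1$ in the Abelian case and level $2$ in the quadratic
case.
\end{lem}

\begin{proof}
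Since $\Lambda$ is saturated in $\Z^{\cA}$, we have $\Lambda^*=\Z^\cA/R$, where $R$ is
the saturation of the subgroup $R_0$ generated by the left sides of
\eqref{conserv}. Let $I\subset\cA$ have complement $J$, and let
$\pi:\Z^\cA\to\Z^J$ be the projection. Then
$\Lambda^*/\langle I\rangle=\Z^J/\pi(R)$ is the quotient of $\Z^J/\pi(R_0)$ by a
finite subgroup. So it is enough to bound the torsion of $\Z^J/\pi(R_0)$.

For a function $u$ on the vertices of $\Gamma$, let $\delta u$ be the function on $J$
that takes the value $u_c+u_{c'}$ on an edge with ends $c,c'$. After changing the
signs of the coordinates $w_i$, the group $\pi(R_0)$ consists of the $\delta u$ with
$u$ integral. A torsion class is represented by an integral vector $\delta u$ with
$u$ rational.

Consider a connected component of the graph formed by all the vertices and the
edges in $J$. On it $u$ is congruent modulo $\Z$ to $\pm t$, for some $t\in\Q$, and
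the sign changes along each edge. If the component is bipartite, we subtract the
function equal to $t$ on one class and $-t$ on the other. This makes $u$ integral
there and does not change $\delta u$. If the component contains an odd cycle, then
$2t\in\Z$. So we can assume that $2u$ is integral, and that $u$ is integral when
$\Gamma$ is bipartite.
\end{proof}

\begin{lem}\label{RankLem}
In the Abelian case the forms $w_1,\ldots,w_k$ span a space of dimension at most
$$ r:=k-s+1\leq g. $$
If $s=1$ they are linearly independent.
\end{lem}

\begin{proof}
Consider the directed graph with a vertex for each component of the ribbon graph
and an upward edge for each cylinder. It is dual to a system of disjoint curves on
the surface, so its first Betti number $r$ is at most $g$. The total length of a
component is the sum of the widths below it and also the sum of the widths above
it. So $(w_i)$ is a $1$-cycle of this graph, which gives the bound.

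A linear relation among the $w_i$ is a combination of the equations
\eqref{conserv}, with coefficients $u_c$ such that $u_c+u_{c'}=0$ across each saddle
connection. If $s=1$, the saddle connections alone connect all the vertices of
$\Gamma$. Then $u$ is a constant $t$ on tops and $-t$ on bottoms, and each $w_i$ has
coefficient zero.
\end{proof}

\subsubsection{The contribution of a diagram}

Let $\sq_\cD(N)$ be the number of square-tiled surfaces with diagram $\cD$ and $N$
squares, each weighted by the inverse order of its automorphism group. The
contribution of $\cD$ to the Masur--Veech volume is
$$ \Vol(\cD)=2d\,\lim_{N\to\infty}N^{-d}\sum_{N'\leq N}\sq_\cD(N'). $$
Labelling the zeros, or using squares of side $1/2$ in the quadratic case as in
\cite{DGZZ1}, multiplies this by a positive rational number. We put
$$ \beta(m)=\frac{1}{e^m-1}, \qquad \beta_q(m)=\frac{q^m}{1-q^m}. $$
Lebesgue measure on a rational subspace of $\Lambda\otimes\R$ is always normalized by
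the lattice points in that subspace.

\begin{prop}\label{CountProp}
We have
\begin{equation}\label{series}
|\Aut\cD|\,\sum_{N}\sq_\cD(N)\,q^N=\sum_{x\in\Lambda\cap C}\ \prod_{i=1}^k w_i(x)\,\beta_q(w_i(x)),
\end{equation}
\begin{equation}\label{integral}
\Vol(\cD)=\frac{2\,I(\cD)}{(d-1)!\,|\Aut\cD|}, \qquad\text{where}\quad
I(\cD)=\int_C\ \prod_{i=1}^k w_i(x)\,\beta(w_i(x))\,dx<\infty.
\end{equation}
\end{prop}

\begin{proof}
A surface together with an identification of its diagram with $\cD$ is given by a
point $x\in\Lambda\cap C$ and, for each cylinder, a height $h_i\geq1$ and one of
$w_i(x)$ twists. It has $\sum h_iw_i(x)$ squares. Summing over the heights gives
\eqref{series}.

On $\overline C$ each $\ell_e$ is bounded by some $w_i$. So the integrand of $I(\cD)$
is continuous on $\overline C$ and decays exponentially. For $q=e^{-\epsilon}$, the
right side of \eqref{series} multiplied by $\epsilon^d$ is a Riemann sum for
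$I(\cD)$, and it tends to $I(\cD)$ as $\epsilon\to0$. Karamata's Tauberian theorem
gives $|\Aut\cD|\sum_{N'\leq N}\sq_\cD(N')\sim I(\cD)N^d/d!$.
\end{proof}

\subsubsection{Amplitude and chain of integration}\label{AmpSec}

To make the integrand algebraic we restore the twists as variables $t_1,\ldots,t_k$.
Set
$$ \hat\Lambda=\Lambda\oplus\Z^k, \qquad
\hat\cA=\cA\cup\{t_i,\ w_i-t_i \mid 1\leq i\leq k\}, $$
and let $\hat C$ be the cone where all members of $\hat\cA$ are positive. The family
$\hat\cA$ has the same level as $\cA$. Indeed, dividing by one of $t_i$, $w_i-t_i$
eliminates the generator $t_i$, and dividing by both also imposes $w_i=0$. So every
quotient of $\hat\Lambda^*$ by a subfamily is the sum of a free group and a quotient
of $\Lambda^*$ by a subfamily of $\cA$.

Let $\T$ now be the $d$-dimensional torus with character group $\hat\Lambda^*$, and
let $z_1,\ldots,z_d$ be a basis of characters. The {\em amplitude} of $\cD$ is
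\begin{equation}\label{omega}
\omega_\cD=\prod_{i=1}^k\frac{z^{w_i}}{1-z^{w_i}}\ \ \frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_d}{z_d},
\end{equation}
a regular form on $U_{\hat\cA}$. The formula $z^a=e^{-a(x)}$ identifies
$\hat\Lambda\otimes\R$ with the identity component of $\T(\R)$. The {\em chain of
integration} $\sigma_\cD$ is the image of $\hat C$. It is a connected component of
$U_{\hat\cA}(\R)$. Integration over $0<t_i<w_i$ produces the factor $w_i$, so for a
suitable orientation
\begin{equation}\label{period}
I(\cD)=\int_{\sigma_\cD}\omega_\cD,
\end{equation}
and the integral converges absolutely.

\section{General case: mixed Tate motives and alternating sums}\label{QuadSec}

In this section we treat the two cases together, with $\nu=1$ for Abelian diagrams
and $\nu=2$ for quadratic ones.

\subsection{Multiple zeta values and real periods}

The {\em alternating multiple zeta values} are the sums
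$$ \sum_{n_1>\cdots>n_p>0}\frac{\epsilon_1^{n_1}\cdots\epsilon_p^{n_p}}{n_1^{s_1}\cdots n_p^{s_p}},
\qquad s_i\geq1,\quad \epsilon_i=\pm1,\quad (s_1,\epsilon_1)\neq(1,1). $$
The weight is $\sum s_i$ and the depth is $p$. The number $1$ has weight and depth
zero. We write $\zeta(s_1,\ldots,s_p)$, with a bar over $s_i$ when $\epsilon_i=-1$.
The {\em multiple zeta values} are those with all $\epsilon_i=1$.

We use the category of mixed Tate motives over $\Z[1/\nu]$ of \cite{DG}. A mixed
Tate motive over $\Q$ belongs to it if, for each prime $p\nmid\nu$, its $l$-adic
realization is unramified at $p$ for some prime $l\neq p$ (\cite{DG}, \S 1). We also
need the following theorem.

\begin{thm}[Brown \cite{Br2} for $\nu=1$, Deligne \cite{Del} for $\nu=2$]\label{BDThm}
Let $M$ be a mixed Tate motive over $\Z[1/\nu]$ with weights in $[0,2d]$. Let
$\omega\in M_{dR}$, and let $\sigma\in M_B^\vee$ be fixed by the real Frobenius. Then
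the period $\langle\omega,\sigma\rangle$ is a rational combination of multiple zeta
values if $\nu=1$, and of alternating multiple zeta values if $\nu=2$, of weight at
most $d$. If $\omega\in F^dM_{dR}$, only weight $d$ is needed.
\end{thm}

The theorem is usually stated as an isomorphism between the graded algebra of
motivic (alternating) multiple zeta values and $\mathcal O(\mathcal U)[t^2]$. Here
$\mathcal U$ is the unipotent part of the motivic Galois group and $t$ is the motivic
$2\pi i$; see \S\S 1--2 of \cite{Gla} for both cases. The algebra of all motivic
periods is $\mathcal O(\mathcal U)[t^{\pm1}]$. Non-negative weights exclude the
negative powers of $t$, and the invariance of $\sigma$ excludes the odd powers.

\subsection{Pullback to the wonderful compactification}

Let $X=X_{\hat\cA}$ and $\Delta$ be given by Theorem \ref{WondThm}, which applies by
Lemma \ref{LevelLem} and \S \ref{AmpSec}. Let $A$ be the union of the irreducible
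components of $\Delta$ along which $\omega_\cD$ has a pole, and $B$ the union of the
others. Let $\overline\sigma_\cD$ be the closure of $\sigma_\cD$ in $X(\R)$.

\begin{lem}\label{PoleLem}
The set $\overline\sigma_\cD$ does not meet $A$.
\end{lem}

\begin{proof}
Let $y\in\overline\sigma_\cD$. The components of $\Delta$ are defined over $\Q$, so
there are real analytic coordinates $u_1,\ldots,u_d$ at $y$ in which $\Delta$ is
$u_1\cdots u_j=0$. Since $\sigma_\cD$ is a connected component of
$(X\setminus\Delta)(\R)$, it contains, near $y$, one of the orthants given by the
signs of $u_1,\ldots,u_j$.

Suppose that $\omega_\cD$ has a pole of order $b\geq1$ along $u_1=0$. Write
$\omega_\cD=u_1^{-b}f\,du_1\wedge\cdots\wedge du_d$. Then $f$ is an analytic function
divided by a monomial in $u_2,\ldots,u_j$, and it is not identically zero on
$u_1=0$. The wall $u_1=0$ of the orthant is open in that real hyperplane, so $f$ is
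nonzero at some point of the wall. Near such a point $|\omega_\cD|$ is not
integrable on the orthant. This contradicts the absolute convergence of
\eqref{period}.
\end{proof}

\begin{lem}\label{MotiveLem}
The relative cohomology $M_\cD=H^d(X_\Q\setminus A,\ B_\Q\setminus A)$ is a mixed Tate
motive over $\Z[1/\nu]$, with weights in $[0,2d]$.
\end{lem}

\begin{proof}
Let $B_J$ run over the intersections of components of $B$, with $B_\emptyset=X$. By
Theorem \ref{WondThm} and the Gysin triangle, the generic fibre of each
$B_J\setminus A$ is mixed Tate. The motive of the pair is the complex formed by these
varieties, so its cohomology objects are mixed Tate motives over $\Q$, as in
\cite{GM}. The weights of $H^d$ of a pair of varieties lie in $[0,2d]$.

Let $p\nmid\nu$ and $l\neq p$ be primes. Each $B_J\setminus A$ is the complement of a
relative normal crossings divisor in a smooth proper scheme over $\Z[1/\nu]$. So the
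higher direct images of $\Q_l$ from $B_J\setminus A$ are lisse on
$\Spec\Z[1/\nu l]$ (\cite{SGA}, Th.~finitude, Appendice). The extension by zero of
$\Q_l$ from $X\setminus\Delta$ to $X\setminus A$ has a finite resolution by sums of
the constant sheaves on the $B_J\setminus A$. Lisse sheaves are stable under kernels,
cokernels and extensions, so its higher direct images are lisse too. The $l$-adic
realization of $M_\cD$ is the generic stalk of one of them, hence is unramified at
$p$.
\end{proof}

\subsection{The contributions as periods}

\begin{thm}\label{MainThm}
Let $\cD$ be a separatrix diagram in a stratum of complex dimension $d$.
\begin{enumerate}
\item In the Abelian case, $\Vol(\cD)$ is a rational linear combination of multiple
zeta values of weight at most $d$.
\item In the quadratic case, $\Vol(\cD)$ is a rational linear combination of
alternating multiple zeta values of weight at most $d$.
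\item If the widths $w_1,\ldots,w_k$ are linearly independent, only weight $d$ is
needed. This holds for every Abelian diagram with connected ribbon graph, and so for
every diagram in a minimal stratum $\cH(2g-2)$.
\end{enumerate}
\end{thm}

\begin{proof}
The form $\omega_\cD$ is defined over $\Q$, is regular on $X_\Q\setminus A$, and has
top degree. So it defines a class in the de Rham realization of $M_\cD$. By Lemma
\ref{PoleLem}, a triangulation of the compact semialgebraic set
$\overline\sigma_\cD$, compatible with $\Delta$, gives a chain in $X\setminus A$ with
boundary in $B$. It consists of real points, so its class is fixed by the real
Frobenius. By \eqref{period} the period of these two classes is $I(\cD)$. Now (1) and
(2) follow from Lemma \ref{MotiveLem}, Theorem \ref{BDThm} and \eqref{integral}.

If the $w_i$ are independent, choose $b_1,\ldots,b_{d-k}\in\hat\Lambda^*$ that complete
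them to a basis over $\Q$. Then $\omega_\cD$ is a rational multiple of
$$ \bigwedge_i d\log(1-z^{w_i})\wedge\bigwedge_j d\log z^{b_j}. $$
All the functions here are units on $U_{\hat\cA}$, so the poles of $\omega_\cD$ are
logarithmic. Thus $\omega_\cD$ is a section of the top term of the complex
$\Omega^\bullet_X(\log\Delta)(-B)$, which computes $M_\cD$ with its Hodge filtration,
and its class lies in $F^d$. The last sentence of (3) follows from Lemma
\ref{RankLem}.
\end{proof}

\begin{rem}{\rm
One should not expect to remove the signs in (2). Take the diagram in
$\cQ(1,1,-1,-1)$ whose ribbon graph consists of a segment joining the two poles and a
planar dumbbell. One cylinder joins the insides of the two loops, which then have a
common length $y$. The other joins the outside of the dumbbell to the segment, and
has width $2x+2y$, where $x$ is the length of the bar. Expanding both factors $\beta$
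in geometric series gives
$$ I(\cD)=\sum_{\substack{n>m>0\\ m\ \mathrm{even}}}\Big(\frac{4}{n^3m}+\frac{2}{n^2m^2}\Big)
=2\zeta(3,1)+\zeta(2,2)+2\zeta(3,\bar1)+\zeta(2,\bar2). $$
By the standard evaluations in weight four this is
$4\,\mathrm{Li}_4(\tfrac12)+\tfrac16\log^42-\zeta(2)\log^22-\tfrac{13}{16}\zeta(4)$.
The usual transcendence conjectures imply that it is not a combination of multiple
zeta values. We do not prove this.
}\end{rem}

\section{Abelian case: logarithmic forms and pole subtraction}\label{AbSec}

The proof of Theorem \ref{MainThm} does not produce the coefficients and does not
control the depth. In the Abelian case we obtain both by a direct recursion, which
is independent of \S \ref{QuadSec}. Let $\cZ(w,p)$ be the $\Q$-span of the multiple
zeta values of weight at most $w$ and depth at most $p$. Multiplying the series shows
that $\cZ(w,p)\,\cZ(w',p')\subset\cZ(w+w',p+p')$. Spaces with a negative index are
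zero.

\subsection{Integration in one variable}

For $\mathbf s=(s_1,\ldots,s_p)$ with $s_i\geq1$, and for $m>0$, let
$$ L_{\mathbf s}(m)=\sum_{n_1>\cdots>n_p>0}\frac{e^{-n_1m}}{n_1^{s_1}\cdots n_p^{s_p}},
\qquad L_\emptyset=1. $$
These functions satisfy
\begin{equation}\label{diffeq}
L_{\mathbf s}'=-L_{(s_1-1,s_2,\ldots,s_p)}\ \text{ if } s_1>1, \qquad
L_{\mathbf s}'=-\beta\,L_{(s_2,\ldots,s_p)}\ \text{ if } s_1=1.
\end{equation}
Let $\cP(w,p)$ be the $\Q$-span of the functions $\zeta(\mathbf s')\,m^jL_{\mathbf s}(m)$,
with $j\geq0$, of total weight at most $w$ and total depth at most $p$. Here $m$ has
weight one and depth zero, and $L_{\mathbf s}$ has the weight and depth of
$\mathbf s$. Set
$$ \cM(w,p)=\cP(w,p)+\sum_{l\geq1}\beta^l\,\cP(w,p-1). $$
Directly from the definition,
\begin{equation}\label{incl}
m\,\cM(w,p)\subset\cM(w+1,p), \qquad \Q[\beta]\,\cM(w,p-1)\subset\cM(w,p).
\end{equation}

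\subsubsection{Reduction to logarithmic poles}

In the coordinate $z=e^{-m}$ we have $dm=-d\log z$ and $\beta\,dm=d\log(1-z)$, while
$\beta^l\,dm$ has a pole of order $l$ at $z=1$.

\begin{lem}\label{PrimLem}
Every element of $\cM(w,p)$ has a primitive in $\cM(w+1,p)$.
\end{lem}

\begin{proof}
Elements of $\cP(w,p)+\beta\,\cP(w,p-1)$ have primitives in $\cP(w+1,p)$, by
\eqref{diffeq} and integration by parts in the power of $m$. Let $l\geq2$ and
$\phi\in\cP(w,p-1)$. From $\beta'=-\beta-\beta^2$ we get
$$ \beta^l\phi=-\frac{(\beta^{l-1}\phi)'}{l-1}-\beta^{l-1}\phi+\frac{\beta^{l-1}\phi'}{l-1}. $$
The first term is the derivative of an element of $\cM(w,p)$. The second has a
smaller $l$. The third lies in $\cM(w-1,p)$ by \eqref{diffeq}. We conclude by
induction on $w$ and, for fixed $w$, on $l$.
\end{proof}

\subsubsection{Pole subtraction}

On $\R((m))[\log m]$ let $T$ be the projection onto the terms $m^j\log^bm$ that are
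unbounded as $m\to0$. Its image and kernel are subalgebras, so it is a Rota--Baxter
operator of weight $-1$, like the polar part used in \cite{CM}. The
{\em renormalized value} of $\Psi$ is the value of $(1-T)\Psi$ at $m=0$, that is, the
constant term of $\Psi$. It is linear in $\Psi$, and it equals $\lim_{m\to0}\Psi$ when
that limit exists. We can therefore evaluate a convergent expression term by term,
even when the terms diverge.

\begin{lem}\label{IntLem}
Let $\Phi\in\cM(w,p)$. If $\Phi$ is integrable near $0$, then
$\int_0^m\Phi\in\cM(w+1,p)$. If $\Phi$ is integrable on $(0,\infty)$, then
$\int_0^\infty\Phi\in\cZ(w+1,p)$.
\end{lem}

\begin{proof}
We first show that if $\mathbf s$ has weight $w'$ and depth $p'$, then
$L_{\mathbf s}$ has near $0$ a convergent expansion in $\R[[m]][\log m]$ with
coefficients in $\cZ(w',p')$. The Laurent coefficients of $\beta$ are rational. So, by
\eqref{diffeq} and induction on the weight, only the constant term needs an argument.
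By the shuffle product, $L_{\mathbf s}$ is a polynomial in $L_{(1)}=-\log m+O(m)$ whose
coefficients are rational combinations of functions $L_{\mathbf s'}$, with
$\mathbf s'$ empty or $s_1'>1$, of weight at most $w'$ and depth at most $p'$; see
\cite{IKZ}. These functions tend to $\zeta(\mathbf s')$ as $m\to0$, which proves the
claim.

Let $\Psi\in\cM(w+1,p)$ be a primitive of $\Phi$. By the claim, its renormalized value
lies in $\cZ(w+1,p)$. This gives the first statement. As $m\to\infty$, the function
$\Psi$ differs by an exponentially small term from a polynomial with coefficients in
$\cZ(w+1,p)$. If $\Phi$ is integrable at infinity, this polynomial is constant. This
gives the second statement.
\end{proof}

\subsection{Slices of the chain of integration}

From now on $\cA$ has level $1$. A {\em face} is a relatively open face $F$ of
$\overline C$, and $W$ denotes its linear span. Each $a\in\cA$ is either zero or
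positive on $F$.

If $I$ is the set of forms that vanish on $F$, the dual of $\Lambda\cap W$ is
$\Lambda^*/\langle I\rangle$, since this group is torsion free. So the restrictions of
the other forms to $W$ again have level $1$. Any basis of $W^*$ chosen among them is
then a $\Z$-basis of $(\Lambda\cap W)^*$. Exchanging one element of such a basis, we
obtain:
\begin{itemize}
\item[$(*)$] In a basis of $W^*$ chosen from $\cA$, every $a\in\cA$ has coordinates in
$\{0,1,-1\}$.
\end{itemize}

Let $J$ be a finite list of members of $\cA$ that are positive on $F$, with
repetitions allowed. Its {\em rank} is the dimension of its span in $W^*$. We write
$\beta_J=\prod_{a\in J}\beta(a)$, and similarly $\beta_{q,J}$. Let $a_0\in\cA$ be
positive on $F$.
\begin{itemize}
\item The pair $(F,J)$ is {\em proper} if $\sum_{a\in J}a>0$ on
$\overline F\setminus\{0\}$.
\item The triple $(F,a_0,J)$ is {\em proper} if $a_0+\sum_{a\in J}a>0$ on
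$\overline F\setminus\{0\}$.
\item The triple is {\em reduced} if $a_0$ is not in the span of $J$ in $W^*$.
\end{itemize}
We slice $F$ by the hyperplanes $a_0=m$ and use two operations. The first is a
partial fraction identity of the kind used for toric arrangements in \cite{DCP}. The
second leads to a signed decomposition of a cone, in the spirit of \cite{Law}. A
distinguished linear form plays a related role in the depth reduction of \cite{CRR}.

\subsubsection{First operation: partial fractions}

\begin{lem}\label{FracLem}
If $(F,a_0,J)$ is proper, then on $F$ we have
$$ \beta_J=\sum_{J'}R_{J'}(\beta(a_0))\,\beta_{J'}, $$
where the $R_{J'}$ are polynomials with integer coefficients and the $J'$ are sublists
of $J$ such that $(F,a_0,J')$ is proper and reduced. The same identity holds on
$\Lambda\cap F$ with $\beta_q$ in place of $\beta$.
\end{lem}

\begin{proof}
Suppose that the triple is not reduced, and let $K$ be a minimal sublist whose span
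contains $a_0$. It is linearly independent. By $(*)$ it splits as $K_+\sqcup K_-$ with
\begin{equation}\label{circuit}
a_0+\sum_{a\in K_-}a=\sum_{a\in K_+}a \qquad\text{on } W.
\end{equation}
Since $1+\beta(m)=e^m\beta(m)$, this gives
$$ \beta(a_0)\,\beta_{K_-}\prod_{a\in K_+}(1+\beta(a))
=(1+\beta(a_0))\,\beta_{K_+}\prod_{a\in K_-}(1+\beta(a)). $$
On expanding, the terms $\beta(a_0)\beta_K$ cancel, and we are left with
\begin{equation}\label{frac}
\beta_K=\beta(a_0)\sum_{K_-\subseteq K'\subsetneq K}\beta_{K'}
-(1+\beta(a_0))\sum_{K_+\subseteq K'\subsetneq K}\beta_{K'}.
\end{equation}
Each $K'$ contains $K_+$ or $K_-$. By \eqref{circuit}, if $a_0$ and all members of $K'$
vanish at a point of $\overline F$, then all members of $K$ vanish there. So replacing
$K$ by $K'$ in $J$ keeps the triple proper. It also shortens $J$, and we conclude by
induction on $|J|$. The last statement follows by evaluating the identity at
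$\epsilon x$, with $q=e^{-\epsilon}$.
\end{proof}

\subsubsection{Second operation: translation along a lattice direction}

\begin{lem}\label{VecLem}
If $(F,a_0,J)$ is reduced, there is $v\in\Lambda\cap W$ such that $a_0(v)=1$,
$a(v)=0$ for $a\in J$, and $a(v)\in\{0,1,-1\}$ for all $a\in\cA$.
\end{lem}

\begin{proof}
Extend $a_0$ and a maximal independent sublist of $J$ to a basis of $W^*$ chosen from
$\cA$. Let $v$ be the vector of the dual basis that corresponds to $a_0$, and apply
$(*)$.
\end{proof}

\subsection{The recursion}

We normalize the measure on a slice $a_0=m$ so that its product with $dm$ is the
measure on $W$.

\begin{prop}\label{RecProp}
Let $F$ be a face, $J$ a list as above of rank at most $p$, and $Q$ a polynomial on
$W$ with rational coefficients. Suppose that $\dim F+\deg Q+|J|\leq w$, and put
$f=Q\prod_{a\in J}a\,\beta(a)$.
\begin{enumerate}
\item If $(F,J)$ is proper, then $\int_Ff\in\cZ(w,p)$.
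\item If $(F,a_0,J)$ is proper, then $\Phi(m)=\int_{F\cap\{a_0=m\}}f$ lies in
$\cM(w-1,p)$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $m\beta(m)$ is continuous on $[0,\infty)$ and decays exponentially. So
properness makes all the integrals below absolutely convergent. We use induction on
$n=\dim F$. For $n=0$ the list $J$ is empty, the integral in (1) is $Q(0)$, and (2) is
void. Let $n\geq1$.

{\em Proof of (2) for a reduced triple.} Take $v$ from Lemma \ref{VecLem}. For each
facet $F'$ of $F$ choose $b\in\cA$ that vanishes on $F'$ and is positive on $F$, and
set $\epsilon(F')=b(v)\in\{0,1,-1\}$. A line parallel to $v$ meets $F$ in an open
interval, which is bounded below because $a_0>0$ on $F$. For almost every line that
meets $F$, the lower end lies in a facet with $\epsilon=1$, and the upper end, if
there is one, lies in a facet with $\epsilon=-1$. A line that misses $F$ meets no facet
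with $\epsilon\neq0$. Hence, outside a null set of lines,
$$ \mathbf 1_F=\sum_{F'}\epsilon(F')\,\mathbf 1_{F'+\R_{>0}v}. $$
If $\epsilon(F')\neq0$, then $\Lambda\cap W$ is the direct sum of $\Z v$ and the lattice
in the span of $F'$. The members of $J$ are constant along $v$, so they are positive on
$F'$. Therefore
\begin{equation}\label{slide}
\Phi(m)=\sum_{F'}\epsilon(F')\int_{y\in F',\ a_0(y)<m}
Q\big(y+(m-a_0(y))v\big)\prod_{a\in J}a(y)\,\beta(a(y))\ dy,
\end{equation}
where the sum is over the facets with $\epsilon(F')\neq0$.

Write $Q(y+(m-a_0(y))v)=\sum_jm^jQ_j(y)$, with $\deg Q_j\leq\deg Q-j$, and consider the
integral in \eqref{slide} with $Q_j$ as its polynomial factor. If $a_0$ vanishes on
$F'$, then $(F',J)$ is proper, and by induction this integral is a constant in
$\cZ(w-1-j,p)$. Otherwise $(F',a_0,J)$ is proper, and by induction the integral is
$\int_0^m\Phi_j$ with $\Phi_j\in\cM(w-2-j,p)$. It then lies in $\cM(w-1-j,p)$ by Lemma
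\ref{IntLem}. In both cases its product with $m^j$ lies in $\cM(w-1,p)$.

{\em Proof of (2) for a triple that is not reduced.} By Lemma \ref{FracLem}, $f$ is a
sum of terms
$$ R_{J'}(\beta(a_0))\cdot\Big(Q\prod_{a\in J\setminus J'}a\Big)\prod_{a\in J'}a\,\beta(a), $$
with $(F,a_0,J')$ proper and reduced. The first factor is constant on each slice. The
degree of the polynomial plus the length of the list is unchanged. The span of $J$
contains $a_0$ and the span of $J'$ does not, so $J'$ has rank at most $p-1$. By the
reduced case and \eqref{incl}, we have
$\Phi\in\Q[\beta]\,\cM(w-1,p-1)\subset\cM(w-1,p)$.

{\em Proof of (1).} The list $J$ is not empty. Apply (2) with $a_0$ a member of $J$, and
integrate over $m$ using Lemma \ref{IntLem}.
\end{proof}

\begin{thm}\label{DepthThm}
Let $\cD$ be an Abelian separatrix diagram of genus $g$, with $k$ cylinders and with $s$
components in its ribbon graph. Then
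$$ \Vol(\cD)\in\cZ(d,r), \qquad r=k-s+1\leq\min(k,g), $$
and an expression of this form is computed from $\cD$ by a finite algorithm.
\end{thm}

\begin{proof}
By Lemma \ref{LevelLem} we can apply Proposition \ref{RecProp} with $F=C$,
$J=(w_1,\ldots,w_k)$ and $Q=1$. Here $\dim C+k=d$, and the rank is at most $r$ by Lemma
\ref{RankLem}. Now use \eqref{integral}. The algorithm consists of the identities
\eqref{frac} and \eqref{slide} and the explicit operations of Lemmas \ref{PrimLem} and
\ref{IntLem}.
\end{proof}

\begin{rem}\label{ExRem}{\rm
For the three-cylinder diagram in $\cH(1,1)$ the widths are $x$, $y$, $x+y$, so $d=5$ and
$r=2$. With $a_0=x+y$, the identity \eqref{frac} reads
$\beta(x)\beta(y)=\beta(a_0)(1+\beta(x)+\beta(y))$, and
$$ I(\cD)=\int_0^\infty m\,\beta(m)^2\Big(\frac{m^3}{6}+2\int_0^m x(m-x)\beta(x)\,dx\Big)dm
=8\zeta(4)-4\zeta(2)\zeta(3). $$
The double pole accounts for the term of weight smaller than $d$.
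}\end{rem}

A stratum contains finitely many diagrams. The surfaces with a given diagram lie in one
connected component of the stratum, since their lengths, heights and twists vary in a
connected set. Summing over diagrams, we obtain the following.

\begin{cor}\label{SumCor}
Let $\cK$ be a connected component of a stratum of dimension $d$ and genus $g$, and let
$c_k(\cK)$ be the contribution of the $k$-cylinder surfaces to its volume. In the
Abelian case $c_k(\cK)\in\cZ(d,\min(k,g))$. In the quadratic case $c_k(\cK)$ is a
rational combination of alternating multiple zeta values of weight at most $d$.
\end{cor}

By \S 1 of \cite{DGZZ1}, the ratio $c_k(\cK)/\Vol(\cK)$ is also the asymptotic
probability that an integral interval exchange, or linear involution, associated with
$\cK$ has exactly $k$ bands of periodic orbits.

\section{Beyond volumes: exact counting}\label{qSec}

The recursion of \S \ref{AbSec} can be applied to the series \eqref{series} itself,
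before any limit is taken. We keep the assumption that $\cA$ has level $1$.

\subsection{Multiple $q$-zeta values}

For $1\leq m\leq\infty$ consider the nested sums of depth $j\geq0$
\begin{equation}\label{nested}
H(m)=\sum_{m>m_1>\cdots>m_j>0}\ \prod_{i=1}^j m_i^{b_i}\,\beta_q(m_i)^{l_i}\ \in\Q[[q]],
\qquad b_i\geq0,\quad l_i\geq1.
\end{equation}
Let $\cZ_q(p)$ be the $\Q$-span of the series $H(\infty)$ of depth at most $p$.
Multiplying the sums shows that $\cZ_q(p)\,\cZ_q(p')\subset\cZ_q(p+p')$. Since
\begin{equation}\label{binom}
\beta_q(m)^l=\sum_{h\geq1}\binom{h-1}{l-1}q^{mh},
\end{equation}
the space $\cZ_q(p)$ is the span of Bachmann's bi-brackets of depth at most $p$. The union
of these spaces is the algebra of multiple $q$-zeta values of \cite{BK}, which contains
the quasimodular forms. Sums over graphs that give quasimodular forms are studied in
\cite{GoM}, and multiple $q$-zeta values are obtained from integrals over Hilbert schemes
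in \cite{Moz}.

The role of $\cM(w,p)$ is now played by the $\Q$-span $\cN(p)$ of the sequences
$$ m\mapsto c\,m^b\,\beta_q(m)^l\,H(m), \qquad m\geq1. $$
Here $b,l\geq0$, $c\in\cZ_q(i)$, and $H$ has depth $j$. We require $i+j\leq p$ if $l=0$, and
$i+j\leq p-1$ if $l\geq1$.

\begin{lem}\label{SumLem}
The space $\cN(p)$ contains $\Q[\beta_q]\,\cN(p-1)$. It is stable under multiplication by
$m$ and under $\Phi\mapsto\sum_{0<t<m}\Phi(t)$. If
$\Phi\in\beta_q\,\Q[\beta_q]\,\cN(p-1)$, then $\sum_{m\geq1}\Phi(m)\in\cZ_q(p)$.
\end{lem}

\begin{proof}
The inclusion and the stability under multiplication are clear. Summing a generator with
$l\geq1$ gives $c$ times a nested sum of depth $j+1$. This proves the last statement, and
it handles the partial sums of such generators. For $l=0$ we sum first over $t$. The sum
of $t^b$ over $m_1<t<m$ is a polynomial in $m$ and $m_1$, where $m_1=0$ if $j=0$. So the
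depth does not increase.
\end{proof}

\subsection{The discrete recursion}

\begin{prop}\label{qProp}
Let $F$ be a face, $J$ a list of rank at most $p$ of members of $\cA$ positive on $F$, and
$P$ a polynomial on $W$ with rational coefficients. Put $f=P\,\beta_{q,J}$.
\begin{enumerate}
\item If $(F,J)$ is proper, then $\sum_{x\in\Lambda\cap F}f(x)\in\cZ_q(p)$.
\item If $(F,a_0,J)$ is proper, then $\Phi(m)=\sum_{x\in\Lambda\cap F,\ a_0(x)=m}f(x)$ lies
in $\cN(p)$.
\end{enumerate}
\end{prop}

\begin{proof}
The series $f(x)$ is divisible by $q^{\sum_{a\in J}a(x)}$, so by properness all the sums
below converge in $\Q[[q]]$. We use induction on $\dim F$. The case $F=\{0\}$ is trivial.

{\em Proof of (2) for a reduced triple.} Take $v$ from Lemma \ref{VecLem}. Let
$\partial_\pm$ be the set of $y\in\overline F\setminus F$ such that $y\pm tv\in F$ for small
$t>0$. Whether this holds depends only on which forms vanish at $y$, so $\partial_+$ and
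$\partial_-$ are unions of faces of smaller dimension. The members of $J$ are positive on
these faces.

Let $x\in\Lambda\cap W$. The values of any $a\in\cA$ at $x-v$ and at $x$ are integers that
differ by at most one. So $a$ has constant sign on the open segment between these points.
The segment is therefore contained in $F$ or disjoint from $F$, and accordingly both sides
of
$$ \mathbf 1_F(x)+\mathbf 1_{\partial_-}(x)=\mathbf 1_F(x-v)+\mathbf 1_{\partial_+}(x-v) $$
equal $1$ or both equal $0$. Since $a_0(x-jv)<0$ for large $j$, summing along the line gives
$$ \mathbf 1_F(x)=\sum_{j\geq1}\mathbf 1_{\partial_+}(x-jv)-\sum_{j\geq0}\mathbf 1_{\partial_-}(x-jv). $$
Hence
$$ \Phi(m)=\Big(\sum_{\substack{y\in\Lambda\cap\partial_+\\ a_0(y)<m}}
-\sum_{\substack{y\in\Lambda\cap\partial_-\\ a_0(y)\leq m}}\Big)
P\big(y+(m-a_0(y))v\big)\,\beta_{q,J}(y). $$
Expand the polynomial in powers of $m$ and split the sums into faces. By induction, a face on
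which $a_0$ vanishes gives a polynomial in $m$ with coefficients in $\cZ_q(p)$. A face on
which $a_0$ is positive gives powers of $m$ times sums, over $0<t<m$ or $0<t\leq m$, of
elements of $\cN(p)$. All these terms lie in $\cN(p)$ by Lemma \ref{SumLem}.

{\em Proof of (2) for a triple that is not reduced.} The lists $J'$ of Lemma \ref{FracLem}
have rank at most $p-1$. So $\Phi\in\Q[\beta_q]\,\cN(p-1)\subset\cN(p)$.

{\em Proof of (1).} Let $a_0$ be a member of $J$ and let $J_0$ be the rest of the list. The
triple $(F,a_0,J_0)$ is proper. Apply Lemma \ref{FracLem} to it. The resulting lists $J'$
have rank at most $p-1$, since their spans lie in the span of $J$ and do not contain $a_0$.
As $\beta_{q,J}=\beta_q(a_0)\,\beta_{q,J_0}$, the sum of $f$ over the slice $a_0=m$ lies in
$\beta_q\,\Q[\beta_q]\,\cN(p-1)$. Now sum over $m$ using Lemma \ref{SumLem}.
\end{proof}

\begin{thm}\label{qThm}
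Let $\cD$ be an Abelian separatrix diagram and let $r=k-s+1\leq g$. Then
$\sum_N\sq_\cD(N)\,q^N$ lies in $\cZ_q(r)$. Equivalently, there are computable polynomials
$P_1,\ldots,P_r$ with rational coefficients such that, for all $N\geq1$,
$$ \sq_\cD(N)=\sum_{j=1}^r\ \sum_{\substack{m_1h_1+\cdots+m_jh_j=N\\ m_1>\cdots>m_j>0,\ \ h_1,\ldots,h_j>0}}
P_j(m_1,\ldots,m_j,h_1,\ldots,h_j). $$
\end{thm}

\begin{proof}
Apply Proposition \ref{qProp} to \eqref{series}, with $F=C$, $J=(w_1,\ldots,w_k)$ and
$P=w_1\cdots w_k$. Lemmas \ref{LevelLem} and \ref{RankLem} give the hypotheses. The second
formulation follows from \eqref{binom}.
\end{proof}

Thus, however many cylinders and zeros an Abelian diagram of genus $g$ has, its square-tiled
surfaces are counted by a sum with polynomial weights over the partitions of $N$ with at most
$g$ different part sizes. For the diagram of Remark \ref{ExRem} the series \eqref{series}
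becomes
$$ \sum_{m>0}\frac{m^4-m^2}{6}\,\beta_q(m)^2
+2\sum_{m_1>m_2>0}m_1m_2(m_1-m_2)\,\beta_q(m_1)^2\,\beta_q(m_2). $$
The argument of this section uses level $1$, and we do not prove an analogue of Theorem
\ref{qThm} for quadratic diagrams.

\end{document}
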